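# Finitely Many Incident Waves Do Not Determine a Smooth Penetrable Obstacle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the map that sends a homogeneous penetrable obstacle to its far-field patterns at a fixed wavenumber. Shape holomorphy makes such maps accessible to high-dimensional approximation and Bayesian inversion, but it does not decide whether the data identify the shape. We prove that they need not. For every wavenumber, every nonzero real contrast and every finite family of incident waves in the plane, there are arbitrarily many distinct smooth Jordan domains with exactly the same far-field patterns. They can be chosen arbitrarily small, or arbitrarily close in measure to a given obstacle. In dimension three and higher we obtain the same result, with smooth solid tori, for axisymmetric incident waves. This includes a single plane wave. The proof uses stacks of thin analytic layers, whose shapes control the analytic continuation of all the scattered fields at once.

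## 1. Introduction

We study the recovery of a bounded domain $D\subset\mathbb R^d$, $d\ge2$, from solutions of the transmission problem
$$
\Delta u+\kappa^2u+q\,1_Du=0,\qquad u-u^{\rm inc}\ \text{radiating}. \tag{1.1}
$$
The wavenumber $\kappa>0$ and the contrast $q=\kappa^2(n_0-1)$ are known, where $n_0\neq1$ is the real refractive index of the obstacle. Given incident waves $u_1^{\rm inc},\dots,u_N^{\rm inc}$, the object of interest is the *shape-to-data map*
$$
\mathcal F:\ D\mapsto(u_1^\infty,\dots,u_N^\infty)\in L^2(\mathbb S^{d-1})^N, \tag{1.2}
$$
where $u_k^\infty$ is the complete far-field pattern produced by $u_k^{\rm inc}$.

Dölz and Henríquez [9] prove that the sound-soft counterpart of (1.2) depends holomorphically on a parametrization of the boundary. They deduce the same for the posterior density in Bayesian shape inversion. Such results explain why the posterior can be approximated efficiently. Whether it can single out the true shape depends on the injectivity of the shape-to-data map.

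The question whether one, or finitely many, far-field patterns determine an obstacle is known as Schiffer's problem. A single pattern depends on as many variables as the unknown boundary, and a positive answer has been widely expected; see [6, 7, 18]. We give a negative answer for the penetrable model (1.1).

### 1.1. Previous Work

The holomorphy results of [9] have been extended to the full Calderón projector on Lipschitz boundaries in [11]. For penetrable scatterers, shape holomorphy is proved in [12, 13], and Bayesian shape inversion is analysed in [15].

In the plane, the far-field patterns of *all* plane waves determine any bounded, compactly supported potential [3, 5], and hence determine $D$. With one wave, uniqueness for (1.1) is known in special classes, notably for convex polygons and polyhedra [10, 14]. For sound-soft obstacles, one wave determines a polyhedral scatterer [1], and a probabilistic version of the problem is treated in [18]. Colton and Sleeman [8] show that finitely many plane waves determine a sound-soft obstacle within a given ball, and that one suffices if the ball is small. To our knowledge, neither an analogue of their theorem nor a counterexample was known for smooth penetrable obstacles.

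Three earlier constructions are related to ours. Sakai [19] found distinct Jordan domains with the same harmonic moments, which is a linear, static analogue of non-uniqueness for one real field. Bonnet-Ben Dhia, Chesnel and Nazarov [4] use a fixed-point argument to construct variable coefficients whose far fields vanish at finitely many pairs of directions. Ammari, Kang, Lee and Lim [2] cancel finitely many scattering coefficients with concentric layers. Here we must match $N$ complete far-field patterns exactly, using one prescribed material and no enclosed cavities.

Our tools for analytic continuation are classical. They are Vekua's complexification [20] and Lewy's reduction of an elliptic equation in two variables to a hyperbolic one [16, 17].

### 1.2. Contributions

**Theorem 1.1.** *Let $\kappa>0$, $q\in\mathbb R\setminus\{0\}$, $N\ge1$ and $L\ge2$.*

1. *Let $d=2$, let $B$ be any open disc, and let $u_1^{\rm inc},\dots,u_N^{\rm inc}$ solve the Helmholtz equation in $B$. Then there are distinct Jordan domains $D_1,\dots,D_L\Subset B$ with $C^\infty$ boundaries such that*
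$$\mathcal F(D_1)=\dots=\mathcal F(D_L).$$
2. *Let $d\ge3$, and let $B$ be an open disc in the meridian half-plane of an axis, at positive distance from the axis. Let the incident waves be invariant under rotations about the axis and solve the Helmholtz equation in the region swept out by $B$. Then the same conclusion holds for the solids obtained by rotating distinct $C^\infty$ Jordan domains $D_1,\dots,D_L\Subset B$.*

*In both cases, given a measurable set $D_0\Subset B$ and $\gamma>0$, one can arrange that $|D_\nu\triangle D_0|<\gamma$ for all $\nu$.*

All these obstacles are smooth and connected, and have connected exterior. In particular, in every dimension one plane wave fails to determine a penetrable obstacle, however small the obstacle is known to be.

The construction is as follows. Each obstacle consists of a fine comb inside a disc $K$ and a stack of thin layers that arch over part of $\partial K$. The scattered fields continue analytically through the layers, down to $\partial K$. Each layer provides one holomorphic function with which to control the continued fields, so sufficiently many layers control all $N$ of them. An obstacle with connected exterior must leave a gap in its cover of $\partial K$. Different obstacles can, however, leave different gaps, and this suffices to control the *differences* of their fields.

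### 1.3. Outline

Section 2 collects the facts needed about the forward problem and its complexification. Section 3 analyses the continuation through a stack of layers and its dependence on their shapes. Theorem 1.1 is proved in Section 4. Consequences for shape inversion are drawn in Section 5, and Section 6 concludes.

## 2. Preliminaries

For a bounded planar Lipschitz domain $U$, let $\mathcal H(U)$ be the Hilbert space of holomorphic functions in the Sobolev space $H^3(U)$. Recall that $H^3(U)$ is a Banach algebra embedded in $C^1(\overline U)$. Recall also that bi-Lipschitz maps of class $H^3$ have inverses of class $H^3$ and preserve $H^3$ under composition, with uniform bounds. We write $f^*(z)=\overline{f(\bar z)}$ and $U^*=\{\bar z:z\in U\}$.

### 2.1. The Forward Problem

We treat both parts of Theorem 1.1 together. For $d=2$, identify the plane with $\mathbb C$. For $d\ge3$, use the meridian coordinate $z=|x'|+\mathrm ix_d$ and multiply all fields by $|x'|^{(d-2)/2}$. Translate so that $B=\{|z|<r_B\}$. The Helmholtz operator becomes the planar operator $\Delta+Q(z,\bar z)$, where
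$$
Q(z,\zeta)=\kappa^2-\frac{(d-2)(d-4)}{(z+\zeta+2R_0)^2},\qquad R_0>r_B .
$$
The word *radiating* always refers to the corresponding function on $\mathbb R^d$. Discs denoted by $K$, $K'$, $K_0$ or $K_1$ are closed, centred at $0$ and contained in $B$.

We may assume that the incident waves are linearly independent. For real $p\in L^\infty$ with compact support in $B$, let $G_pf$ be the radiating solution of
$$(\Delta+Q+qp)G_pf=-f.$$
Let $u_p$ be the vector of the $N$ total fields for the coefficient $qp$. We regard it as a function with values in $\mathbb C^N=\mathbb R^m$, $m=2N$. Each of its $m$ real components solves the equation, and
$$
u_\rho-u_p=qG_p\big((\rho-p)u_\rho\big). \tag{2.1}
$$

We use the standard consequences of Rellich's lemma, unique continuation and elliptic regularity [7]. The operator $G_p$ exists and depends analytically on $p$. Its kernel is symmetric. It maps compactly supported elements of $H^{-1}$ to $H^1_{\rm loc}$, and measures compactly supported in $B$ to $L^2_{\rm loc}$. On the set of functions $0\le\rho\le1$ supported in a fixed compact subset of $B$, the map $\rho\mapsto u_\rho$ is continuous from the weak-$*$ topology to $C^1_{\rm loc}(B)$. This last fact follows from local $W^{2,4}$ estimates, compactness and uniqueness.

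Fix a disc $K_0\supset D_0$. A *background* is a function $p\in C(K_0)$ with $0<p<1$, extended by zero. We write $v=u_p$ for its total field. The background is *nondegenerate* if the $m$ real components of $v$ are linearly independent. By unique continuation, they are then independent on every open subset of $B$.

### 2.2. Complexified Solutions

We recall two results of Vekua [20, Chapter I].

First, if $U\subset B$ is simply connected and $(\Delta+Q)v=0$ in $U$, then $v(z)=V(z,\bar z)$ for a holomorphic function $V$ on $U\times U^*$. This function depends continuously on $v$ and solves $4\partial_z\partial_\zeta V+QV=0$. We apply this to each real component of the background field, so that $V$ takes values in $\mathbb C^m$. Dot products are bilinear.

Second, there is a Riemann function $R(z,\zeta;z',\zeta')$, holomorphic on $B^4$. It solves the same equation in $(z,\zeta)$, equals $1$ if $z=z'$ or $\zeta=\zeta'$, and is real if $\zeta=\bar z$ and $\zeta'=\bar z'$.

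**Lemma 2.1.** *Let $U\Subset B$ be a simply connected Lipschitz domain and $z_0\in U$. For $S,\psi\in\mathcal H(U)$ with $S(\overline U)\subset B$, set*
$$
T[S,\psi](z)=-\operatorname{Im}\int_{z_0}^zR\big(z,\bar z;z',S(z')\big)\,\psi(z')\,dz' .
$$

1. *The function $T[S,\psi]$ solves $(\Delta+Q)T=0$ and depends smoothly on $(S,\psi,z_0)$ with values in $H^4(U)$. The function $T[S,\psi]+\operatorname{Im}\int_{z_0}^z\psi$ depends smoothly on these data with values in $H^5(U)$.*
2. *Let $\Gamma$ be an oriented smooth crosscut of $U$ through $z_0$, and let $U^-$ be the part of $U$ on its right. Suppose that $S=\bar z$ and $\psi\,dz=\varsigma\,ds$ on $\Gamma$, with $\varsigma$ real. Then $(\Delta+Q)(1_{U^-}T)=\varsigma\,ds|_\Gamma$ in $U$.*

*Proof.* Apply $\partial_z\partial_{\bar z}$ to the integral. No boundary term arises, since $\partial_\zeta R=0$ for $z=z'$. This gives the equation.

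Next expand $R$ in its power series. The spectral radii of $z$, $\bar z$ and $S$ are less than $r_B$, and taking a primitive gains one derivative on holomorphic functions. Hence the series converges normally in $H^4(U)$. If $R$ is replaced by $R-1$, both first derivatives of the integral are integrals of the same kind, without boundary terms. This proves the first item.

For $z\in\Gamma$, integrate along $\Gamma$. The integral is then real, and so is the contribution to its gradient obtained by differentiating the kernel. Differentiating the endpoint shows that the normal derivative of $T$ into $U^-$ is $\varsigma$. Since $T=0$ on $\Gamma$, the second item follows. ∎

Call $z\in B\setminus K_0$ *regular* if the $m+1$ functions
$$
\zeta\mapsto V_1(z,\zeta),\ \dots,\ V_m(z,\zeta),\ 1/\zeta \tag{2.2}
$$
are linearly independent near $\zeta=\bar z$. Call a disc $K$ *admissible* if $K_0\subset\operatorname{int}K$ and every point of $\partial K$ is regular.

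**Lemma 2.2.** *For a nondegenerate background, the non-regular points form a discrete subset of $B\setminus K_0$. Hence all but countably many discs larger than $K_0$ are admissible.*

*Proof.* Fix an open disc $U\subset B\setminus K_0$. It suffices to find $\zeta_0,\dots,\zeta_m\in U^*$ for which the determinant of the values of (2.2) is not identically zero in $z\in U$. Suppose that there are none. Cramer's rule then gives holomorphic functions $c:U\to\mathbb C^m$ and $g:U\to\mathbb C$, not both zero, with $c\cdot V=g/\zeta$.

Set $\phi_n=c^{(n)}(z)\cdot V(z,\zeta)$. These functions span a space of dimension at most $m$ over the meromorphic functions of $z$. The equation for $V$ gives
$$
\partial_\zeta\phi_{n+1}=\partial_z\partial_\zeta\phi_n+\tfrac14Q\phi_n,\qquad \phi_0=g/\zeta .
$$
By this recursion, every $\phi_n$ continues in $\zeta$ along a path that avoids $0$, stays in $\operatorname{Re}\zeta>-r_B$, and eventually follows the positive real axis. Along this path $Q\to\kappa^2$.

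If $g\not\equiv0$, induction and Cauchy's estimates in $z$ give
$$
\frac{\phi_n(z,\zeta)}{\zeta^{n-1}\log\zeta}\longrightarrow\frac{(\kappa^2/4)^n}{(n-1)!}\,g(z)\qquad(n\ge1,\ \zeta\to+\infty).
$$
These distinct growth rates contradict the bound on the dimension.

Suppose that $g\equiv0$ and that $\phi_k$ is the first nonzero term. It is independent of $\zeta$, and $\zeta^{-n}\phi_{k+n}\to(\kappa^2/4)^n\phi_k/n!$. This gives the same contradiction.

Thus every $\phi_n$ vanishes. Taylor's formula yields $c(z')\cdot V(z,\zeta)=0$ for $z'$ near $z$. Nondegeneracy forces $c=0$, which is a contradiction. ∎

### 2.3. The Data Space

Let $K_0\subset\operatorname{int}K$. Denote by $X=X_K$ the real Hilbert space of $N$-tuples of radiating solutions outside $K$ whose traces lie in $H^{7/2}(\partial K;\mathbb R^m)$. We identify such a tuple with its trace. For real $a$ with compact support in $\operatorname{int}K$, put
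$$
\mathcal Ca=qG_p(av)\in X .
$$

Every $\ell\in X^*$ defines an $\mathbb R^m$-valued function $w_\ell$ in $\operatorname{int}K$ through
$$
\ell(G_pf)=\int w_\ell\cdot f,\qquad f\in L^2_{\rm comp}(\operatorname{int}K;\mathbb R^m).
$$
Taking $G_pf$ to be a test function shows that $(\Delta+Q+qp)w_\ell=0$. Moreover, $w_\ell$ determines $\ell$. Indeed, elements of $X$ with analytic trace are dense and extend across $\partial K$, so a cutoff shows that they have the form $G_pf$.

For scalar solutions near $\partial B$, let
$$[f,g]=\oint(f\,\partial_ng-g\,\partial_nf)\,ds,$$
where the integral is over a circle in $B$ close to $\partial B$. The circle may be moved within the region where both functions solve the equation. If $w$ solves the background equation in $B$, Green's formula gives
$$
[(G_pf)_k,w]=\int f_kw. \tag{2.3}
$$
Define the closed subspace of finite codimension
$$
Y=\big\{\varphi\in X:\ \text{the matrix }([\varphi_k,v_l])_{k,l}\text{ is symmetric}\big\},
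$$
and let $\mathsf P$ be the orthogonal projection onto $Y$. By (2.3), an element of $X$ lies in $Y$ whenever it agrees near $\partial B$ with $G_p(v\mu)$ for a real measure $\mu$ compactly supported in $B$.

The next lemma expresses reciprocity and conservation of energy.

**Lemma 2.3.** *There is $\delta_1>0$ with the following property. Let $\varphi,\tilde\varphi\in X$ have norm at most $\delta_1$ and agree near $\partial B$ with $u_\rho-v$ and $u_{\tilde\rho}-v$, for real $\rho,\tilde\rho$. If $\mathsf P\varphi=\mathsf P\tilde\varphi$, then $\varphi=\tilde\varphi$.*

*Proof.* The quadratic map $W(\varphi)=([v_k+\varphi_k,v_l+\varphi_l])_{k,l}$ vanishes at $\varphi$ and $\tilde\varphi$ by Green's formula. The kernel of $W'(0)$ is $Y$, so $W'(0)$ is bounded below on $Y^\perp$. Therefore
$$
\|\varphi-\tilde\varphi\|\le C|W'(0)(\varphi-\tilde\varphi)|\le C'\delta_1\|\varphi-\tilde\varphi\|,
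$$
and it suffices to take $\delta_1<1/C'$. ∎

## 3. Analytic Continuation Through Parametric Layers

Throughout this section, $p$ is a nondegenerate background and $K$ is an admissible disc of radius $r$. We fix an arc
$$I=\{re^{\mathrm i\theta}:|\theta-\theta_0|\le\alpha_0\},\qquad 0<\alpha_0<\pi.$$

### 3.1. A Stack of Layers

Choose $\alpha_0<\alpha_1<\alpha_2<\alpha_3<\alpha_4<\pi$. Given $M\in\mathbb N$, let $g(\xi)=(\xi/\alpha_1)^{2n}$, with $n$ so large that $g(\alpha_2)>4^{M+2}$. For small $t>0$ put $t_j=4^jt$ and
$$
F(\xi)=r\exp\big(\mathrm i\theta_0-\mathrm i\xi-tg(\xi)\big),\qquad
\mathcal R=\{\xi=x+\mathrm iy:\ |x|\le\alpha_4,\ -2t\le y\le t_{M+1}\}.
$$
For small $t$, the map $F$ is conformal near $\mathcal R$, and $F(\mathcal R)$ lies in any prescribed annulus around $\partial K$. Moreover, $F(x+\mathrm iy)\in K$ exactly when $y\le\beta(x)$, where $\beta$ is even and $\beta=tg+O(t^2)$ in $C^1$. Thus the curves $y=t_j$, $1\le j\le M$, pass over $I$, while the parts $|x|\ge\alpha_2$ of $F(\mathcal R)$ lie in $\operatorname{int}K$.

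Near $F(\mathcal R)$, let $A(z)$ be the holomorphic $m\times M$ matrix with columns
$$
A_j(z)=\partial_\eta\Big[(F^*)'(\eta)\,V\big(z,F^*(\eta)\big)\Big]\Big|_{\eta=F^{-1}(z)-2\mathrm it_j}. \tag{3.1}
$$

**Lemma 3.1.** *There is $M$ such that, for all sufficiently small $t$, the matrix $A(z)$ has rank $m$ at every $z\in I$.*

*Proof.* For $t=0$, the function of $\eta$ in (3.1) is $-\zeta\partial_\zeta(\zeta V(z,\zeta))$ with $\zeta=re^{\mathrm i(\eta-\theta_0)}$. Its components are linearly independent because $z$ is regular. By compactness of $I$, there is $M$ such that its $\eta$-derivatives of orders $0,\dots,M-1$ at $\eta=F^{-1}(z)$ span $\mathbb C^m$ for every $z\in I$.

Fix this $M$. As $t\to0$, the divided differences of the columns $A_1,\dots,A_M$ converge, uniformly on $I$, to nonzero multiples of those derivatives. ∎

Fix such $M$ and $t$. Define the *floor* by $b(x)=\beta(\min\{|x|,\alpha_1\})$. It satisfies $-t<b<2t$, and $b<\beta$ for $|x|>\alpha_1$. Set
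$$
\Omega(\alpha,\tau)=F(\{|x|<\alpha,\ b(x)<y<\tau\}),\qquad
\Omega=\Omega(\alpha_4,t_{M+1}),\qquad \Omega_0=\Omega(\alpha_2,3t).
$$
The fields will be continued to
$$
\mathcal D=\{|z|>r-\eta_0\}\setminus F(\mathcal R\cap\{y\le b(x)\}).
$$
Here $\eta_0>0$ is so small that $\{|z|\ge r-\eta_0\}$ avoids $K_0$, the bottom edge of $F(\mathcal R)$, and its parts $|x|\ge\alpha_2$.

The circle $\partial K$ lies in $\mathcal D$ except for the segment $|x|\le\alpha_1$ of the floor. Near that segment, the exterior of $K$ lies in $\Omega_0$. Interior regularity therefore gives, for radiating solutions $\varphi$ in $\mathcal D$,
$$
\|\varphi\|_X\le C\big(\|\varphi\|_{H^4(\Omega_0)}+\|\varphi\|_{H^{-5}(\mathcal D\cap B)}\big). \tag{3.2}
$$

The shape parameter is $h=(h_1,\dots,h_M)\in\mathcal H(\Omega)^M$, with $\|h\|\le\delta_0$ for a small fixed $\delta_0>0$. Take $\chi\in C_c^\infty(-\alpha_4,\alpha_4)$ with $\chi=1$ on $[-\alpha_3,\alpha_3]$, and define on $\Omega$
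$$
\xi_j=F^{-1}-\mathrm it_j+h_j,\qquad f_j=\xi_j^{-1},\qquad
\lambda_j=y-t_j+\chi(x)\operatorname{Im}h_j .
$$
The $j$-th *layer* is $\{0<\lambda_j<\epsilon\}$. Its ends do not depend on $h$. Where $\chi=1$, the conformal map $\xi_j$ straightens both of its faces. By the coarea formula, $\epsilon^{-1}$ times the indicator function of the layers converges to the measure
$$
\mu_h=\sum_{j=1}^M|\nabla\lambda_j|^{-1}\,ds|_{\{\lambda_j=0\}} .
$$

### 3.2. Shape Dependence in the Thin-Layer Limit

On $\Omega_j=\Omega(\alpha_2,t_j+t/4)$, $1\le j\le M$, define
$$
S_j=f_j^*\circ\xi_j,\qquad \psi_j(z)=(f_j^*)'(\xi_j(z))\,V(z,S_j(z)),\qquad T_j=T[S_j,\psi_j], \tag{3.3}
$$
componentwise, with base point $f_j(0)$. The mirror image of $\Omega_j$ in the line $y=t_j$ is relatively compact in $\Omega$. Hence, for small $\delta_0$, the function $f_j^*$ is evaluated only at a fixed positive distance from the boundary of its domain. This is why no regularity is lost in (3.3).

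On the curve $\lambda_j=0$ we have $S_j=\bar z$ and $\psi_j\,dz=v\,|\nabla\lambda_j|^{-1}ds$. By Lemma 2.1,
$$
\mathcal B(h)=qG_p(v\mu_h)+q\sum_{j=1}^M1_{\Omega_j\cap\{\lambda_j<0\}}\,T_j \tag{3.4}
$$
is a radiating solution in $\mathcal D$. It is the analytic continuation, from outside, of $qG_p(v\mu_h)$.

**Theorem 3.2.** *For small $\delta_0$, the map $h\mapsto\mathcal B(h)$ is of class $C^2$ with values in $Y$. Let $\mathcal B'$ be its derivative at $0$, and let $X_I\subset X$ consist of the elements whose trace is supported in $I$. Then there is a bounded linear map $\mathcal E:X_I\to\mathcal H(\Omega)^M$ such that $\mathcal B'\mathcal E-\mathrm{Id}:X_I\to X$ is compact.*

*Proof.* **Step A: Differentiability.** On compact subsets of its domain, $f_j$ depends smoothly on $h_j$. The holomorphic functional calculus in $H^3$ shows that $S_j$ and $\psi_j$ depend smoothly on $h$ in $\mathcal H(\Omega_j)$. By Lemma 2.1, $T_j$ depends smoothly on $h$ in $H^4(\Omega_j)$.

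The curves $\lambda_j=0$ also vary smoothly with $h$, and they stay away from $\overline{\Omega_0}$. Hence each term of (3.4) is $C^2$ with values in both spaces on the right of (3.2). Thus $\mathcal B$ is $C^2$ with values in $X$. Its values lie in $Y$, since $\mathcal B(h)=qG_p(v\mu_h)$ near $\partial B$.

**Step B: The principal part.** Differentiate (3.3) at $h=0$. The terms containing the variation of $f_j^*$ or of the base point involve only interior values of $h_j$, so they are compact operators. Varying the argument $\xi_j$ in $\psi_j$ produces exactly $A_jh_j$. The first term of (3.4) is smoothing on $\Omega_0$. By the first item of Lemma 2.1,
$$
\mathcal B'h=-q\operatorname{Im}\int^zA(z')h(z')\,dz'\qquad\text{in }H^4(\Omega_0), \tag{3.5}
$$
modulo a compact operator.

**Step C: A right parametrix.** For $\phi\in X_I$, let
$$
\Psi(z)=\frac{\mathrm i}{2\pi}\int_0^{2\pi}\frac{z+re^{\mathrm i\theta}}{z-re^{\mathrm i\theta}}\,\phi(re^{\mathrm i\theta})\,d\theta .
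$$
This function is holomorphic off $I$, and the exterior trace of $\operatorname{Im}\Psi$ is $\phi$. The jump $\omega$ of $\Psi'$ across $\partial K$ lies in $H^{5/2}(\partial K)$ and is supported in $I$.

By Lemma 3.1, $A$ has a smooth right inverse $A^+$ on a neighbourhood of $I$ in $\partial K$. Let $h=\mathcal E\phi$ be the Cauchy integral over $I$ whose jump is $-q^{-1}A^+\omega$. Cauchy integrals map $H^{5/2}(\partial K)$ to $H^3$ on each side of the circle, so $\mathcal E$ is bounded.

The function $qAh+\Psi'$ has no jump across $I$. It is therefore holomorphic in a fixed neighbourhood of $\overline{\Omega_0}$, with bound $C\|\phi\|$. By (3.5), the map $\phi\mapsto\mathcal B'h-\operatorname{Im}\Psi$ is compact into $H^4(\Omega_0)$. On compact subsets of $\mathcal D$, each of its two terms is compact by interior regularity. Taking traces on $\partial K$ completes the proof. ∎

### 3.3. A Layer of Positive Thickness

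To pass to actual layers we need an estimate that does not raise the floor. We state it in coordinates that straighten one layer.

Let $\mathcal U=\{x+\mathrm iy:|x|<\alpha,\ b(x)<y<H\}$, where $b$ is Lipschitz and $-H+4c\le b\le-4c$ for some $c>0$. Put $\mathcal U_-=\mathcal U\cap\{y<-c\}$. Let $f\in\mathcal H(\mathcal U)$ take values in $F(\mathcal R)$. For complex $\tau$ define
$$
\begin{aligned}
J(\tau,y)&=f'(\tau+\mathrm iy)\,(f^*)'(\tau-\mathrm iy),\\
v^0(\tau,y)&=V\big(f(\tau+\mathrm iy),f^*(\tau-\mathrm iy)\big),\\
P(\tau,y)&=J(\tau,y)\Big(Q\big(f(\tau+\mathrm iy),f^*(\tau-\mathrm iy)\big)+q1_{(0,\epsilon)}(y)\Big).
\end{aligned}
$$

**Lemma 3.3.** *Let $0<\epsilon<c$ and $\alpha'<\alpha$. Suppose that $w\in L^2(\mathcal U)\cap H^3(\mathcal U_-)$ solves $\Delta w+Pw=0$ in $\mathcal U$. Then, for $0<y<\epsilon$, the function $w(\cdot,y)$ extends holomorphically to*
$$
\mathcal O_y=\{x+\mathrm is:\ |x|<\alpha',\ |s|<y-b(x)\},
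$$
*and*
$$
\|(w-v^0)(\cdot,y)\|_{H^3(\mathcal O_y)}\le C\Theta,\qquad
\Theta=\epsilon^{1/2}+\|w-v^0\|_{L^2(\mathcal U)}+\|w-v^0\|_{H^3(\mathcal U_-)} .
$$
*The constant is independent of $\epsilon$ and $y$. It is uniform for $f$ bounded in $H^3$ and $b$ with bounded Lipschitz constant.*

*Proof.* **Step A: Real estimates.** The difference $e=w-v^0$ satisfies $\Delta e+Pe=-k$, where $k=q1_{(0,\epsilon)}(y)Jv^0$. On compact subsets of $\mathcal U$, all $x$-derivatives of $P$ are bounded, and those of $k$ are $O(\epsilon^{1/2})$ in $L^2$. Caccioppoli's inequality for $x$-difference quotients therefore bounds each $\partial_x^le$ in $H^1$ on such sets by $C_l\Theta$.

For $|x|<\alpha'$ put
$$
d_l(x)=\|\partial_x^le(x,\cdot)\|_{H^1(b(x),H-c)}+\|\partial_x^{l+1}e(x,\cdot)\|_{L^2(b(x),H-c)} .
$$
The interior bounds, the $H^3$ bound near the floor and the trace theorem give
$$
\|d_0\|_{L^\infty}+\|d_1\|_{L^\infty}+\|d_2\|_{L^2}\le C\Theta . \tag{3.6}
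$$

**Step B: Lewy's extension.** For each $x$, consider the characteristic diamond
$$\Delta_x=\{(s,y):\ b(x)<y-|s|,\ y+|s|<H-c\}.$$
On it, solve the wave equation
$$
\partial_s^2E=\partial_y^2E+P(x+\mathrm is,y)E+k(x+\mathrm is,y),\qquad
E|_{s=0}=e,\quad\partial_sE|_{s=0}=\mathrm i\,\partial_xe . \tag{3.7}
$$
Since $P$ and $k$ are holomorphic in $x+\mathrm is$, the function $(\partial_x+\mathrm i\partial_s)E$ solves the homogeneous equation. Its initial value is zero. Its initial velocity is $\mathrm i(\Delta e+Pe+k)=0$. Hence it vanishes, and $E$ is the holomorphic extension of $e$ in its first variable. Differentiating (3.7) is legitimate on compact subdiamonds, by Step A and finite speed of propagation.

**Step C: Estimates up to the floor.** Set
$$\|E\|_x=\|E\|_{L^\infty(\Delta_x)}+\sup_y\|\partial_sE(\cdot,y)\|_{L^2_s}.$$
Since $P$ is bounded, d'Alembert's formula and Gronwall's inequality bound this norm by the $H^1\times L^2$ norm of the initial data and the $L^2(\Delta_x)$ norm of the source.

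Write $E_l=\|\partial_x^lE\|_x$, $P_l=\|\partial_x^lP\|_{L^2(\Delta_x)}$ and $k_l=\|\partial_x^lk\|_{L^2(\Delta_x)}$. Differentiating (3.7) gives
$$
\begin{aligned}
E_0&\le C(d_0+k_0),\\
E_1&\le C(d_1+k_1+P_1E_0),\\
E_2&\le C(d_2+k_2+P_1E_1+P_2E_0).
\end{aligned}
$$
The function $f'$ is bounded, $f''$ is uniformly square integrable on vertical segments, and $f'''\in L^2(\mathcal U)$. In the variables $y\pm s$, this shows that $P_1$ is bounded in $L^\infty_x$ and $P_2$ in $L^2_x$. Likewise, $k_0,k_1=O(\epsilon^{1/2})$ in $L^\infty_x$, and $k_2=O(\epsilon^{1/2})$ in $L^2_x$.

By (3.6), each of $E_0,E_1,E_2$ has $L^2_x$ norm at most $C\Theta$. Since $E$ is holomorphic, this is the stated $H^3$ estimate. ∎

### 3.4. Realization by Smooth Jordan Domains

Let $K_1$ be a disc that contains $K_0$ in its interior and is disjoint from $F(\mathcal R)\cup\overline{\mathcal D}$. Let $\mathscr A$ be a bounded finite-dimensional family of functions
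$$a=c_0\,1_{K_1}+a',\qquad a'\in C_c^\infty(\operatorname{int}K_1),$$
where $c_0$ is fixed and $a\ge1$ on $K_1$.

**Theorem 3.4.** *For small $\epsilon>0$ there are $C^\infty$ Jordan domains $D_\epsilon(h,a)\subset K\cup F(\mathcal R)$, indexed by $\|h\|\le\delta_0$ and $a\in\mathscr A$, with the following properties.*

1. *Outside $K$, the domain consists exactly of the $M$ layers.*
2. *For fixed $\epsilon$, its indicator function is continuous in $L^1$ under weak convergence of $h$ and convergence of $a$. As $\epsilon\to0$, it converges weakly-$*$ to $p$, uniformly in $(h,a)$.*
3. *If $u$ is its total field, then $u-v$ continues analytically from near $\partial B$ to a radiating solution $\varphi_\epsilon(h,a)$ in $\mathcal D$, and*
$$
\lim_{\epsilon\to0}\ \sup_{h,a}\big\|\epsilon^{-1}\varphi_\epsilon(h,a)-\mathcal B(h)-\mathcal Ca\big\|_X=0 . \tag{3.8}
$$

*Proof.* **Step A: The domain.** Choose a smooth $p_\epsilon$ on $K_1$ with $0\le p_\epsilon\le\max p$ and $\|p_\epsilon-p\|_{L^2}\le\epsilon^2$. For small $\epsilon$, the density $\rho=p_\epsilon+\epsilon a$ satisfies $0<\rho<1$ on $K_1$.

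In Cartesian coordinates $(x_1,x_2)$, cut the plane into horizontal strips of height $1/n$. In each strip, take the longest rectangle of full height contained in $K_1$, if there is one. In that rectangle, take the *tooth*
$$
0<x_2-l/n<\rho(x_1,l/n)/n,
$$
where $l/n$ is the height of its bottom side. As $n\to\infty$, the indicator function of the teeth converges weakly to $\rho1_{K_1}$, uniformly in $a$. It therefore converges in $H^{-1}$. Fix $n$ so large that the $H^{-1}$ error is at most $\epsilon^2$ and the ends of the teeth do not depend on $a$.

The teeth and layers have pairwise disjoint closures. Join one end of each to a common tree of narrow corridors. The corridors run in $\{|z|<r-\eta_0\}$, outside the rectangles and outside $F(\mathcal R)$. Leave the other ends free, and round all corners. These modifications can be chosen independently of $(h,a)$, away from $F(\mathcal R\cap\{|x|\le\alpha_3\})$, and with total area at most $\epsilon^4$.

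The result is a smooth Jordan domain $D$. If $\Lambda$ denotes the union of the layers, then
$$
1_D=p+\epsilon a+1_\Lambda+e_\epsilon,\qquad\|e_\epsilon\|_{H^{-1}}\le C\epsilon^2 . \tag{3.9}
$$
The first two items follow. For the continuity statement, note that weakly convergent holomorphic functions converge locally uniformly, together with their derivatives.

**Step B: The physical field.** All limits below are uniform in $(h,a)$. By Section 2.1, $u\to v$ in $C^1_{\rm loc}(B)$. Inserting (3.9) in (2.1) gives
$$
\epsilon^{-1}(u-v)\longrightarrow qG_p\big((a+\mu_h)v\big)\qquad\text{in }L^2_{\rm loc}. \tag{3.10}
$$
The obstacle stays a fixed distance from $\overline{\Omega_0}$, so the convergence also holds in $H^4(\Omega_0)$.

**Step C: Removing the layers.** Choose $\alpha_3=\tau_0>\tau_1>\dots>\tau_M=\alpha_2$, and put $u^{(0)}=u$. Starting with the lowest layer, we construct functions $u^{(j)}$ on $\Omega(\tau_j,t_{M+1})$ such that:

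- $u^{(j)}$ solves the equation with the layers $1,\dots,j$ removed;
- $u^{(j)}=u$ above layer $j$;
- $u^{(j)}\to v$ in $L^2$ and in $H^4(\Omega(\tau_j,3t))$.

Step B gives these properties for $j=0$, since the obstacle also stays away from $\overline{\Omega(\alpha_3,3t)}$.

Suppose that $u^{(j-1)}$ has been constructed. Apply Lemma 3.3 to $w=u^{(j-1)}\circ f_j$, with $H=2t_j$, $c=t/4$, and widths $\tau_j<\alpha'<\alpha<\tau_{j-1}$. For small $\delta_0$, the transformed floor is a Lipschitz graph with the required bounds. No higher layer meets this chart, because $3t_j<t_{j+1}$. The induction hypothesis and interior regularity give $\Theta\to0$.

For $0<\sigma<\epsilon$, use the holomorphic extension of $w(\cdot,\sigma)$ to define, on $\Omega(\tau_j,t_j+t/4)$,
$$
S_{j,\sigma}=f_j^*(\xi_j-2\mathrm i\sigma),\qquad
\psi_{j,\sigma}=(f_j^*)'(\xi_j-2\mathrm i\sigma)\;w(\xi_j-\mathrm i\sigma,\sigma).
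$$
By Lemma 3.3, these functions converge in $H^3$ to those in (3.3), uniformly in $\sigma$. Taking $f_j(\mathrm i\sigma)$ as base point, we obtain $T[S_{j,\sigma},\psi_{j,\sigma}]\to T_j$ in $H^4$. Set
$$
u^{(j)}=u^{(j-1)}+q\int_0^\epsilon1_{\{\lambda_j<\sigma\}}\,T[S_{j,\sigma},\psi_{j,\sigma}]\,d\sigma .
$$

On the curve $\lambda_j=\sigma$ we have $S_{j,\sigma}=\bar z$ and $\psi_{j,\sigma}\,dz=u\,|\nabla\lambda_j|^{-1}ds$. By Lemma 2.1 and the coarea formula, applying $\Delta+Q$ to the added term gives $q1_{\{0<\lambda_j<\epsilon\}}u$. This removes layer $j$ from the equation. The added term vanishes above that layer, and it equals
$$
\epsilon\,q\,1_{\{\lambda_j<0\}}T_j+o(\epsilon)
$$
both in $L^2$ and in $H^4(\Omega(\tau_j,3t))$. This completes the induction.

Finally, let $\varphi_\epsilon=u^{(M)}-v$ in $\mathcal D\cap\Omega$, and $\varphi_\epsilon=u-v$ in the rest of $\mathcal D$. This is a radiating solution in $\mathcal D$. Adding the above expansions to (3.10), comparing with (3.4) and using (3.2) gives (3.8). ∎

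## 4. Application to the Inverse Obstacle Problem

Theorem 3.2 gives control of the data up to a finite-dimensional obstruction. We first choose the background so that the only obstruction is the one handled by Lemma 2.3.

### 4.1. Choice of the Background

**Lemma 4.1.** *The nondegenerate backgrounds are open and dense among all backgrounds.*

*Proof.* Openness is clear. For $c\in\mathbb C^N$, let $u^c$ be the total field of the incident wave $\sum_kc_ku_k^{\rm inc}$. Nondegeneracy means that $c\mapsto\operatorname{Re}u^c$ is injective.

In a given open set of backgrounds, choose $p$ for which the kernel of this map has minimal dimension. The rank is then constant near $p$, so every kernel element $c$ extends to a smooth family of kernel elements. Suppose that $c\neq0$. Then $u^c=\mathrm iw$ with $w$ real and nonzero. Differentiating in a direction $\dot p\in C(K_0)$ and using (2.1) gives
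$$
q\operatorname{Im}G_p(\dot p\,w)=\operatorname{Re}u^{\dot c}.
$$
The right side lies in a fixed finite-dimensional space. Hence $G_p(\dot p\,w)$ is real for all $\dot p$ in a subspace of finite codimension.

A real radiating solution has zero flux, so it vanishes outside $K_0$ by Rellich's lemma. By (2.3), every $\dot p$ in that subspace satisfies $\int\dot p\,w\,w'=0$ for all solutions $w'$ of the background equation in $B$. By unique continuation, these are infinitely many independent conditions. This is a contradiction. ∎

**Proposition 4.2.** *Every nonempty open set of backgrounds contains a nondegenerate $p$ for which there is a disc $K_1$, with $K_0\subset\operatorname{int}K_1$, having the following property. If $w:\operatorname{int}K_1\to\mathbb R^m$ solves the background equation and $v\cdot w=0$, then $w=\mathsf Av$ for a constant skew-symmetric matrix $\mathsf A$.*

*Proof.* **Step A: A finite-dimensional annihilator.** Start with a nondegenerate background in the given set, and with an admissible disc $K'$. Cover $\partial K'$ by the interiors of two arcs, and construct a stack for each. Let $K_1$ contain $K'$ and both stacks in its interior.

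By Theorem 3.2 and a partition of unity, the operator
$$
\mathcal L_p(h^1,h^2,a)=\mathcal B_1'h^1+\mathcal B_2'h^2+\mathcal Ca,\qquad a\in L^2(K_0),
$$
has a right inverse modulo compact operators. Its range in $X_{K'}$ is therefore closed and has finite codimension.

Keep the geometry fixed and vary $p$. The operator $\mathcal L_p$ depends smoothly on $p$, and the codimension of its range is upper semicontinuous. Hence this codimension is constant on some open set of nearby backgrounds. There, the annihilators $\mathcal N(p)\subset X_{K'}^*$ of the ranges form a smooth vector bundle. Choose $p$ in this open set to be a polynomial on $K_0$.

**Step B: Identification of $\mathcal N(p)$.** Let $\ell\in\mathcal N(p)$, extend it to a smooth local section of the bundle, and put $w=w_\ell$. Since the section annihilates $\mathcal Ca$ for all $a\in L^2(K_0)$, the identity $v\cdot w=0$ holds on $K_0$ along the whole section.

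Differentiate this identity in a direction $\dot p$. In $\operatorname{int}K_0$, the derivatives $\dot v$ and $\dot w$ differ from $q(\operatorname{Re}G_p)(\dot p\,v)$ and $q(\operatorname{Re}G_p)(\dot p\,w)$ by solutions of the homogeneous equation. Those solutions are smooth there. It follows that
$$
z\mapsto\int\operatorname{Re}G_p(z,z')\,H(z,z')\,\dot p(z')\,dA(z'),\qquad
H(z,z')=w(z)\cdot v(z')+v(z)\cdot w(z'), \tag{4.1}
$$
is smooth in $\operatorname{int}K_0$ for every $\dot p\in C_c(\operatorname{int}K_0)$.

In $\operatorname{int}K_0$, the operator $\operatorname{Re}G_p$ is a classical pseudodifferential operator with principal symbol $|\xi|^{-2}$, and $H$ is real analytic. Suppose that $H\not\equiv0$, and let $n$ be its least order of vanishing on the diagonal. Then the operator (4.1) has principal symbol
$$
\sum_{|\alpha|=n}\frac{(-\mathrm i)^n}{\alpha!}\,\partial_{z'}^\alpha H(z,z)\,\partial_\xi^\alpha|\xi|^{-2},
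$$
where the derivatives are taken in real coordinates.

This symbol is not identically zero. Indeed, in complex notation the derivatives of $1/(\xi\bar\xi)$ are nonzero multiples of the independent functions $\xi^{-1-k}\bar\xi^{-1-l}$. A classical operator with nonzero principal symbol cannot map all compactly supported continuous functions to smooth ones, as the closed graph theorem and oscillating test functions show. Hence $H\equiv0$.

The vectors $v(z')$ span $\mathbb R^m$. Thus $H\equiv0$ gives first $w=\mathsf Av$ on $K_0$ for a constant matrix $\mathsf A$, and then $\mathsf A+\mathsf A^\top=0$.

**Step C: Conclusion.** Let $w$ be as in the statement. Define $\ell(\varphi)=\sum_k[\varphi_k,w_k]$, with the bracket taken on a circle in $\operatorname{int}K_1$ that surrounds both stacks. Green's formula gives $w_\ell=w$ and
$$
\ell(\mathcal Ca)=q\int a\,v\cdot w=0,\qquad
\ell(\mathcal B_\nu(h))=q\int v\cdot w\,d\mu_h=0\quad(\nu=1,2).
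$$
Hence $\ell\in\mathcal N(p)$. By Step B, $w=\mathsf Av$ on $K_0$, and unique continuation extends this identity to $\operatorname{int}K_1$. ∎

**Corollary 4.3.** *Let $p$ and $K_1$ be as in Proposition 4.2, and let $K_1\subset\operatorname{int}K$. Then $\mathcal C\big(C_c^\infty(\operatorname{int}K_1)\big)$ is dense in $Y\subset X_K$.*

*Proof.* If $\ell\in X_K^*$ annihilates this space, then $v\cdot w_\ell=0$ on $K_1$. Thus $w_\ell=\mathsf Av$ in $\operatorname{int}K$, with $\mathsf A$ skew-symmetric. By (2.3), $\ell(\varphi)=\sum_{k,l}\mathsf A_{kl}[\varphi_k,v_l]$, and this vanishes on $Y$. ∎

### 4.2. Proof of Theorem 1.1

**Step A: Geometry.** Choose $p$ and $K_1$ as in Proposition 4.2, with $\|p-1_{D_0}\|_{L^1}<\gamma$. Choose an admissible disc $K$ containing $K_1$ in its interior. Take $L$ open arcs of $\partial K$ with disjoint closures, called the *gaps*, and let $I_\nu$ be the complement of the $\nu$-th gap.

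For each $I_\nu$, construct a stack as in Section 3.1, taking $t$ and $\eta_0$ small enough for Section 3.4 to apply with this $K_1$. Denote the corresponding maps by $\mathcal B_\nu$. For small $t$, stack $\nu$ does not meet the ray through the midpoint of its own gap. Every other stack crosses that ray outside $K$. Domains built from different stacks are therefore distinct.

**Step B: The linear problem.** For $\mathbf h=(h^1,\dots,h^L)$ define
$$
\mathcal G(\mathbf h)=\big(\mathcal B_\nu(h^\nu)-\mathcal B_1(h^1)\big)_{\nu=2}^L\in Y^{L-1}.
$$
We claim that $\mathcal G'(0)$ has closed range of finite codimension.

Take smooth functions $\chi_\nu$ on $\partial K$ that equal $1$ near the closure of gap $\nu$ and vanish near the closures of the other gaps. Given $\phi_2,\dots,\phi_L\in X$, put $\phi_1=0$ and
$$
\tilde\phi_\nu=\phi_\nu-\sum_{k=1}^L\chi_k\phi_k .
$$
Then $\tilde\phi_\nu\in X_{I_\nu}$ and $\tilde\phi_\nu-\tilde\phi_1=\phi_\nu$. By Theorem 3.2, the choice $h^\nu=\mathcal E_\nu\tilde\phi_\nu$ is a right inverse of $\mathcal G'(0)$ modulo compact operators. This proves the claim.

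By Corollary 4.3, there is a finite-dimensional space $Z\subset C_c^\infty(\operatorname{int}K_1)^{L-1}$ such that
$$(\mathbf h,\mathbf a)\mapsto\mathcal G'(0)\mathbf h+\mathcal C\mathbf a,\qquad \mathbf a\in Z,$$
is onto $Y^{L-1}$. Let $e\mapsto(\mathbf h(e),\mathbf a(e))$ be a bounded linear right inverse.

**Step C: Choice of parameters.** Let $\mathscr K$ be the closed ball of radius $\delta$ in $Y^{L-1}$. By Theorem 3.2, we can fix $\delta>0$ so small that, for all $e\in\mathscr K$, each $\|h^\nu(e)\|\le\delta_0$ and
$$
\|\mathcal G(\mathbf h(e))-\mathcal G(0)+\mathcal C\mathbf a(e)-e\|\le\delta/3 .
$$
By Corollary 4.3, choose $\mathbf a_0\in C_c^\infty(\operatorname{int}K_1)^{L-1}$ with
$$\|\mathcal G(0)+\mathcal C\mathbf a_0\|\le\delta/3.$$
Next set
$$
a^1=c_01_{K_1},\qquad a^\nu=c_01_{K_1}+(\mathbf a_0+\mathbf a(e))_\nu\quad(\nu\ge2),
$$
with $c_0$ so large that all these functions are at least $1$ on $K_1$.

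Let $D_\nu(e)$ and $\varphi_\nu(e)$ be the domain and the continued field given by Theorem 3.4 for stack $\nu$ and parameters $(h^\nu(e),a^\nu)$. Put
$$
\Phi(e)=\epsilon^{-1}\big(\mathsf P(\varphi_\nu(e)-\varphi_1(e))\big)_{\nu=2}^L .
$$
The common term $\mathcal C(c_01_{K_1})$ cancels in these differences. By Theorem 3.4, we can finally fix $\epsilon$ so small that, for all $e\in\mathscr K$ and all $\nu$,
$$
\|\Phi(e)-e\|\le\delta,\qquad\|\varphi_\nu(e)\|_X\le\delta_1,\qquad|D_\nu(e)\triangle D_0|<\gamma . \tag{4.2}
$$
The last inequality follows from weak-$*$ convergence, since
$$|D\triangle D_0|=\int_{D_0}(1-1_D)+\int_{B\setminus D_0}1_D\longrightarrow\|p-1_{D_0}\|_{L^1}.$$

**Step D: The fixed point.** The map $\Phi$ is weakly continuous on $\mathscr K$. Indeed, if $e_n\rightharpoonup e$, then the indicator functions of the domains converge in $L^1$. The total fields therefore converge near $\partial B$. The fields $\varphi_\nu(e_n)$ are bounded in $X$, and unique continuation identifies each of their weak limit points with $\varphi_\nu(e)$.

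The ball $\mathscr K$ is convex, and it is compact and metrizable in the weak topology. By (4.2), the map $e\mapsto e-\Phi(e)$ sends it into itself. The Schauder–Tychonoff theorem gives $e\in\mathscr K$ with $\Phi(e)=0$.

Lemma 2.3 now yields $\varphi_1(e)=\dots=\varphi_L(e)$. Hence, for each of the $N$ incident waves, the distinct domains $D_1(e),\dots,D_L(e)$ produce the same scattered field outside $B$. Their far-field patterns coincide. ∎

## 5. Implications for Shape Inversion

### 5.1. Determining Sets of Incident Directions

In the plane, Theorem 1.1 is sharp with respect to the number of measurements.

**Corollary 5.1.** *Let $d=2$, and fix $\kappa$, $q\neq0$ and a disc $B$. The far-field patterns of the plane waves with directions in a set $\Sigma\subset\mathbb S^1$ distinguish all smooth Jordan domains $D\Subset B$ if and only if $\Sigma$ is infinite.*

*Proof.* Finite sets are excluded by Theorem 1.1. An infinite set has an accumulation point, so analyticity in the incident direction gives the patterns for all directions. These determine the Cauchy data on $\partial B$ by the standard density argument [7]. The Cauchy data determine a bounded planar potential [3], and hence determine $D$. ∎

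### 5.2. Bayesian Shape Inversion

Consider any statistical experiment whose law depends on the obstacle only through $\mathcal F(D)$. Examples are noisy far-field samples as in [9, Section 5.2], with any number of observation directions and repetitions.

**Corollary 5.2.** *Let $D_1,\dots,D_L$ be as in Theorem 1.1, and let $2\delta$ be their least mutual distance in any metric on shapes. For every estimator $\widehat D$ there is $\nu$ such that*
$$
\mathbb P_{D_\nu}\big(\operatorname{dist}(\widehat D,D_\nu)<\delta\big)\le1/L .
$$
*If a prior gives positive mass to each $D_\nu$, then their posterior odds equal their prior odds at every noise level.*

*Proof.* All $L$ obstacles induce the same law for the data. The $L$ events in the statement are disjoint, so one of them has probability at most $1/L$. The second assertion is Bayes' formula. ∎

## 6. Conclusion and Outlook

We have shown that no finite family of incident waves at one wavenumber determines a smooth, simply connected, homogeneous penetrable obstacle in the plane. The ambiguity can involve any finite number of obstacles. It occurs at every size and is dense in measure, so the theorem of Colton and Sleeman has no analogue for (1.1).

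The result has three limitations. For $d\ge3$, it covers only axisymmetric incident waves, and several plane waves in general directions would require a substitute for conformal coordinates. The obstacles have fine structure, and we give no bound on their curvature, so nothing follows for convex or star-shaped obstacles. Finally, the proof relies on waves passing through many layers, and it does not apply to the sound-soft model of [9].
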